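\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[H\"older transfer and logarithmic stability]{H\"older Transfer of Stability and Logarithmic Stability for the Fractional Anisotropic Calder\'on Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fractional anisotropic Calder\'on problem with source-to-solution measurements on an open set. Firstly, we prove that the fractional measurements determine the classical ones with a H\"older modulus of continuity. This removes the logarithmic loss and the flatness assumption from the transfer theorem of Baers and R\"uland, and improves their double logarithmic estimate for isotropic coefficients to a logarithmic one. Secondly, we prove that the fractional measurements determine an arbitrary closed manifold of bounded geometry with a logarithmic modulus. Examples show that both moduli are optimal up to the exponents. As a result of independent interest, we obtain logarithmic stability for the unique continuation of waves up to the maximal domain, and hence for Gel'fand's inverse problem with heat semigroup data.
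\end{abstract}

\maketitle

\section{Introduction}

We ask how much stability is lost in passing from fractional to classical measurements, and how stably the fractional measurements determine the metric. We treat the two settings considered by Baers and R\"uland \cite{BR25}: closed Riemannian manifolds, and the spectral Dirichlet fractional Laplacian on a bounded Lipschitz domain. Throughout, $s\in(0,1)$ and $n\ge2$.

\subsection{Stability for the fractional Calder\'on problem on closed manifolds}

\subsubsection{Set-up}
Let $(M,g)$ be a closed, connected, smooth $n$-dimensional Riemannian manifold, let $P=-\Delta_g$, and let $O\subset M$ be open. We write $\widetilde H^{r}(O)$ for the closure of $C_c^\infty(O)$ in $H^r(M)$, and a subscript $\diamond$ indicates vanishing mean. Negative powers of $P$ are defined spectrally and annihilate constants. The fractional ($r=s$) and classical ($r=1$) source-to-solution maps are
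\[
L_{r,O}:\widetilde H^{-r}_\diamond(O)\to H^r(O),\qquad f\mapsto (P^{-r}f)|_O .
\]
As in \cite{BR25}, the metric is known on $O$, so we compare metrics $g_1,g_2$ with $g_1=g_2$ on $O$. We impose the following bounds, relative to a fixed background metric on $M$.

\smallskip
\textbf{Assumption (A1):} $\theta_1\le g\le\theta_1^{-1}$ for some $\theta_1\in(0,1)$.

\textbf{Assumption (A2):} $|\nabla g|\le\theta_2$ for some $\theta_2>0$.
\smallskip

If in addition $O$ is flat, \cite[Theorem 1.2]{BR25} shows that an error $\eps$ in $L_{s,O}$ causes an error of at most $C|\log\eps|^{-\beta}$ in $L_{1,O'}$, for $O'\Subset O$. Whether the logarithm is necessary is left open in \cite[Remark 3.9]{BR25}.

\subsubsection{Main results}
Our first theorem shows that it is not.

\begin{thm}[H\"older transfer]\label{thm:holder}
Let $O'\Subset O\subset M$ be non-empty and open. Let $g_1,g_2$ satisfy (A1), (A2) and agree on $O$. There are $C>0$ and $\alpha\in(0,1)$, depending only on $s,M,O,O',\theta_1,\theta_2$, such that
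\[
\|L^1_{1,O'}-L^2_{1,O'}\|_{\widetilde H^{-1}_\diamond(O')\to H^1(O')}\le C\,\|L^1_{s,O}-L^2_{s,O}\|^{\alpha}_{L^2_\diamond(O)\to L^2(O)} .
\]
\end{thm}

The norm on the right is dominated by the norm $\widetilde H^{-s}_\diamond(O)\to H^s(O)$ used in \cite{BR25}. The estimate fails in general for $\alpha=1$ (Proposition \ref{prop:nolip}). For one measurement we obtain a modulus of the kind anticipated in \cite[Remark 3.9]{BR25}.

\begin{thm}[Single measurement transfer]\label{thm:single}
In the setting of Theorem \ref{thm:holder}, let $f\in\widetilde H^{-s}_\diamond(O)$, $E\ge\|f\|_{H^{-1}}$ and $\eps\in(0,\frac12)$. If $\|L^1_{s,O}f-L^2_{s,O}f\|_{L^2(O)}\le\eps E$, then
\[
\|L^1_{1,O}f-L^2_{1,O}f\|_{H^1(O')}\le CE\exp\big(-c|\log\eps|^{1/2}\big),
\]
where $C,c>0$ depend only on $s,M,O,O',\theta_1,\theta_2$.
\end{thm}

\begin{rmk}
We do not know whether a H\"older estimate holds for a single measurement. Note also that $E$ must be the same in the hypothesis and in the conclusion. Adding to $f$ a rapidly oscillating function in $C_c^\infty(O')$, with small $H^{-1}$ norm and huge $H^{-s}$ norm, hardly changes either difference but makes a hypothesis relative to $\|f\|_{H^{-s}}$ void. Theorem \ref{thm:single} should thus be compared with \cite[Proposition 3.8]{BR25}, where $\|f\|_{H^{-s}}$ appears on both sides, rather than with the mixed form in \cite[Theorem 1.1]{BR25}.
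\end{rmk}

A transfer theorem controls the metric only if the classical problem is known to be stable, and we know of no such estimate for general metrics. Our next result does not need one. For $\Lambda\ge1$, let $\mathcal M(n,\Lambda)$ be the class of closed, connected, smooth Riemannian $n$-manifolds with
\[
\operatorname{diam}\le\Lambda,\qquad \operatorname{inj}\ge\Lambda^{-1},\qquad |\operatorname{Sec}|\le\Lambda^2 .
\]

\begin{thm}[Logarithmic stability for general metrics]\label{thm:log}
Let $(M_1,g_1),(M_2,g_2)\in\mathcal M(n,\Lambda)$ share an open set $O$ on which $g_1=g_2$ and which contains a ball of radius $r_0$. There are $\eps_0,\beta,C>0$, depending only on $n,s,\Lambda,r_0$, such that the following holds for $0<\eps<\eps_0$. Assume that either
\begin{enumerate}
\item[(i)] $\|L^1_{s,O}-L^2_{s,O}\|_{L^2_\diamond(O)\to L^2(O)}\le\eps$, or
\item[(ii)] $\|e^{-tP_1}-e^{-tP_2}\|_{L^2(O)\to L^2(O)}\le\eps$ for all $t\in[\eps,1]$.
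\end{enumerate}
Then there is a diffeomorphism $\Phi:M_1\to M_2$ with
\begin{equation}\label{eq:bilip}
e^{-\eta}g_1\le\Phi^*g_2\le e^{\eta}g_1,\qquad \eta=C|\log\eps|^{-\beta}.
\end{equation}
\end{thm}

Case (i) is a stability estimate for the inverse problem of \cite{FGKU25}. Its modulus is optimal up to the value of $\beta$ (Proposition \ref{prop:nolog}). Case (ii) is Gel'fand's inverse problem with heat semigroup data. We make no attempt to optimize $\alpha$ or $\beta$.

\subsection{Stability for the spectral fractional Laplacian}\label{sec:introspec}

\subsubsection{Set-up}
Let $A\Subset\Omega\subset\R^n$ be bounded, connected Lipschitz domains with $\Omega\setminus\overline A$ connected, and let $O\Subset\Omega\setminus\overline A$ be open. We consider symmetric matrices $a\in C^1(\Omega)$ which satisfy (A1), (A2) and equal the identity in $\Omega\setminus A$. Now $P=-\nabla\cdot a\nabla$ with Dirichlet boundary conditions, and $L_{r,O}f=(P^{-r}f)|_O$, with no condition on the mean.

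\subsubsection{Main results}

\begin{thm}\label{thm:spectral}
Theorems \ref{thm:holder} and \ref{thm:single} hold for such coefficients $a_1,a_2$, with the subscripts $\diamond$ removed and with constants depending on $\Omega$ and $A$ instead of $M$.
\end{thm}

\begin{cor}[Isotropic coefficients]\label{cor:iso}
Let $n\ge3$ and $t>n/2$. Let $a_j=\gamma_j\operatorname{Id}$ be as above, with $\|\gamma_j\|_{H^{t+2}(\Omega)}\le\theta_3$. There are $C,\beta>0$, depending only on $s$, $t$, the sets and the a priori bounds, such that $\|L^1_{s,O}-L^2_{s,O}\|_{L^2(O)\to L^2(O)}\le\eps<\frac12$ implies
\[
\|\gamma_1-\gamma_2\|_{L^\infty(\Omega)}\le C|\log\eps|^{-\beta}.
\]
\end{cor}

The modulus in \cite[Corollary 1.8]{BR25} is double logarithmic. The one above has the same form as the lower bound which \cite[Section 5]{BR25} gives for matrix-valued coefficients.

\subsection{On unique continuation for waves up to the maximal domain}
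The proof of Theorem \ref{thm:log} rests on the following quantitative form of Tataru's theorem \cite{T95}.

\begin{thm}\label{thm:ucp}
Let $(M,g)\in\mathcal M(n,\Lambda)$ and $\rho>0$. There are $C,\beta>0$, depending only on $n,\Lambda,\rho$, such that for all $p\in M$, $r,T\ge\rho$, $N\ge1$ and $\|u\|_{H^1(M)}\le1$,
\[
\sup_{|t|\le T}\|\cos(t\sqrt P)u\|_{L^2(B(p,r))}\le e^{-N}\quad\Longrightarrow\quad\|u\|_{L^2(B(p,r+T))}\le CN^{-\beta}.
\]
\end{thm}

By finite speed of propagation, the radius $r+T$ cannot be increased.

\subsection{Main ideas and outline of the argument}
Let $\eps=e^{-N}$ be the error in the fractional data. We proceed in three steps.

Firstly, the fractional data give moments of the difference of the two wave kernels. Polynomial approximation then shows that the heat semigroups differ on $\omega\Subset O$ by $\exp(-c(N^2/t)^{1/3})$ at time $t$. Integrating in $t$ gives Theorem \ref{thm:single}, but no H\"older bound.

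Secondly, we use this estimate only at times of size $\tau=L/N$, with $L$ a large constant. There the error is $\exp(-cL^{2/3}/\tau)$, which beats the cost $e^{C/\tau}$ of controlling the heat flow from $\omega$. Running the same controls on both manifolds, we construct an operator $U:L^2(M_1)\to L^2(M_2)$ which intertwines the two semigroups up to an error $\eps^{1/L}$. This extends the comparison to long times and proves Theorem \ref{thm:holder}.

Thirdly, Theorem \ref{thm:ucp} shows that $U$ almost preserves distances to the measurement set, which leads to Theorem \ref{thm:log}. To prove Theorem \ref{thm:ucp}, we show that a weighted norm of the heat flow in complex time obeys an elliptic differential inequality, and we apply the maximum principle. The number of propagation steps is then bounded independently of the distance to the light cone. This avoids a second logarithm.

\subsection{Relation to the literature}
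The fractional Calder\'on problem was introduced in \cite{GSU20}. Uniqueness on closed manifolds is due to \cite{F24,FGKU25}, where the data are reduced to the heat kernel by a moment argument; our first step is a quantitative variant of that idea. Reductions to the classical problem were found in \cite{CGRU23,R23} and quantified in \cite{BR25}, the work closest to ours. For exterior data on $\R^n$, a transfer with double logarithmic loss was obtained in \cite{BR26}; we do not treat that setting. Uniqueness for the smooth classical anisotropic problem was recently announced in \cite{OAI26}, and we do not use it.

Computing inner products of controlled states from the data, and recovering distance functions by unique continuation, are the basic ideas of the boundary control method \cite{BK92}. To our knowledge, the best stability estimates for Gel'fand's problem in general geometry, formulated for spectral data, are double logarithmic \cite{BKL22,Lu25}. The last, purely geometric step of our proof is taken from \cite{FILLN}.

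Complex time methods for the unique continuation of waves go back to \cite{Rob91,T95}. Logarithmic estimates at a positive distance from the light cone are proved in \cite{LL19}, see also \cite{BKL22}. Up to the cone, Filippas and Oksanen \cite{FO25} obtain a double logarithmic estimate, for the flat wave operator with a potential, and ask whether it is optimal. Our weight corresponds to their foliation by hyperboloids. The computation in Section \ref{sec:ucp} follows the logarithmic convexity method \cite{AN67,Poon96}; we have not seen it combined with holomorphy in this way. Instability through high angular frequencies goes back to \cite{M01}.

\subsection{Outline of the article}
Section \ref{sec:prel} collects the tools. Section \ref{sec:manifold} treats closed manifolds and Section \ref{sec:spectral} the Dirichlet problem. Section \ref{sec:opt} contains the two counterexamples.

\section{Preliminaries}\label{sec:prel}

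We write $\|\cdot\|$ for $L^2$ norms and the associated operator norms, $(\cdot,\cdot)$ for inner products and dual pairings, and $D_r=L^1_{r,O}-L^2_{r,O}$. For $\omega\subset O$, we let $J_j$ be extension by zero from $L^2(\omega)$ to the $j$-th manifold or domain, so that $J_j^*$ is restriction. The constants $C,c>0$ depend only on the a priori data and may change from line to line. In the Dirichlet setting, all conditions on means are to be ignored.

\subsection{Functional calculus}
Under (A1), the non-zero spectrum of $P_j$ lies in $[\bar\lambda,\infty)$ for a uniform $\bar\lambda>0$. Moreover, the $H^{\pm1}$ norms are uniformly equivalent to $\|(1+P_j)^{\pm1/2}\cdot\|$.

By finite speed of propagation, $\cos(t\sqrt{P_j})\varphi$ is supported within distance $|t|$ of $\supp\varphi$. As long as this neighbourhood is compactly contained in $O$, the wave does not depend on $j$, and we drop the index. As in \cite{CGT82}, we use the formula
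\begin{equation}\label{eq:gauss}
e^{-P/(4z)}=\sqrt{z/\pi}\int_\R e^{-zt^2}\cos(t\sqrt P)\,dt,\qquad \Re z>0 .
\end{equation}
It implies $\|e^{-tP}f\|_{L^2(E)}\le e^{-\dist(E,\supp f)^2/(4t)}\|f\|$ for measurable sets $E$.

The next lemma lets us pass to the natural topologies.

\begin{lem}\label{lem:smooth}
Let $O'\Subset O''\Subset O$. There is a linear map $\mathcal S$ on $C_c^\infty(O')$ which preserves means and satisfies $\supp\mathcal S\varphi\subset O''$, $\|\mathcal S\varphi\|_{H^1}\le C\|\varphi\|_{H^{-1}}$, and
\[
(D_1f,\varphi)=(D_1f,\mathcal S\varphi)\quad\text{for all }f\in\widetilde H^{-1}_\diamond(O).
\]
If $\varphi$ has mean zero, then also $D_1\varphi=D_1\mathcal S\varphi$.
\end{lem}

\begin{proof}
Take $\varrho\in C_c^\infty((-d,d))$ with integral one, where $d$ is small, and set $\mathcal S=\int\varrho(t)\cos(t\sqrt P)\,dt$. The Fourier transform of $\varrho$ decays rapidly, which gives the norm bound. By the wave equation, $\varphi-\mathcal S\varphi=P_jw$ with
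\[
w=\int\varrho(t)\int_0^t(t-t')\cos(t'\sqrt P)\varphi\,dt'\,dt .
\]
The function $w$ is supported in $O''$ and does not depend on $j$. Hence $(P_j^{-1}f,\varphi-\mathcal S\varphi)=(f,w)$ for both $j$. If $\varphi$ has mean zero, so does $w$, and $P_j^{-1}(\varphi-\mathcal S\varphi)=w$.
\end{proof}

\subsection{The spectral inequality}
Let $\omega\subset M$ be non-empty and open. The Lebeau--Robbiano inequality \cite{LR95,JL99} states that
\begin{equation}\label{eq:SI}
\|u\|\le e^{C_0(\kappa+1)}\|u\|_{L^2(\omega)}\quad\text{for all }\kappa\ge0\text{ and }u\in\operatorname{Ran}1_{[0,\kappa^2]}(P).
\end{equation}
The constant $C_0$ is uniform under (A1), (A2), see \cite[Section 1.3.2]{LL21}. It is also uniform in $\mathcal M(n,\Lambda)$ for balls $\omega$ of a given radius. Indeed, by $C^{1,\alpha}$ precompactness \cite{And90}, this class consists, up to isometry, of finitely many manifolds carrying metrics with uniform bounds (A1), (A2). For the same reason, $\bar\lambda$ and the Sobolev constants are uniform in $\mathcal M(n,\Lambda)$.

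We use \eqref{eq:SI} in a dual form. The underlying observation estimate at one time is standard, cf.\ \cite{AEWZ14}.

\begin{lem}\label{lem:control}
Assume \eqref{eq:SI}. There are $C_1,\tau_0>0$, depending only on $C_0$, such that for $0<\tau\le\tau_0$ the operator $S=e^{-\tau P}$ can be written as
\[
S=SJQ+R,\qquad \|Q\|\le K:=e^{C_1/\tau},\qquad\|R\|\le\delta:=e^{-1/\tau},
\]
where $Q$ takes values in $L^2(\omega)$.
\end{lem}

\begin{proof}
Split $u$ at the frequency $\kappa=(C_0+2)/\tau$ and apply \eqref{eq:SI} to the low frequencies of $Su$. This gives
\[
\|Su\|\le e^{C_0(\kappa+1)}\|J^*Su\|+2e^{C_0(\kappa+1)-\tau\kappa^2}\|u\|.
\]
Since $C_0\kappa-\tau\kappa^2\le-4/\tau$, we obtain $S^2\le K^2SJJ^*S+\delta^2$ for suitable $C_1,\tau_0$. Thus $SS^*\le BB^*$ for the row operator $B=(KSJ,\ \delta\operatorname{Id})$. By Douglas' lemma \cite{D66}, $S$ is the product of $B$ and a contraction.
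\end{proof}

\subsection{Reconstruction from distance functions}

\begin{thm}[{\cite[Theorem 1.2(2)]{FILLN}}]\label{thm:FILLN}
There are $h_0,C>0$, depending only on $n,\Lambda$, such that the following holds for $0<h<h_0$. Let $M\in\mathcal M(n,\Lambda)$, and let $Y$ be a finite $h$-net, containing the centre, of a ball of radius larger than $\Lambda^{-1}$. Let $\mathcal R\subset\R^Y$ be a finite set whose Hausdorff distance in $\ell^\infty$ from $\{d(x,\cdot)|_Y:x\in M\}$ is less than $h$. Then the data $\mathcal R$ determine a Riemannian manifold which admits a $(1+Ch^{1/12})$-bi-Lipschitz diffeomorphism onto $M$.
\end{thm}

\section{Proof of the main results for the closed manifold setting}\label{sec:manifold}

Except in Section \ref{sec:ucp}, we write $N=|\log\eps|$. We may assume that $N$ is large, because $D_1$ is uniformly bounded.

\subsection{From the fractional data to the heat semigroup}

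\begin{lem}\label{lem:moment}
Let $d>0$, and let $\mu$ be a measure on $[0,\infty)$ of total variation at most one. Set
\[
W(t)=\int\cos(t\sqrt\lambda)\,d\mu(\lambda),\qquad V(x)=\int\lambda^{-s}\big(1-\cos(x\sqrt\lambda)\big)\,d\mu(\lambda).
\]
Assume that $W=0$ and $|V|\le\eps$ on $[-d,d]$. Then, with $C,c$ depending only on $s,d$,
\[
\sup_{0<\tau\le T}\Big|\int e^{-\tau\lambda}\,d\mu(\lambda)\Big|\le C\exp\big(-c(N^2/T)^{1/3}\big)\qquad\text{for } N^{-1}\le T\le N.
\]
\end{lem}

\begin{proof}
By \eqref{eq:gauss},
\begin{equation}\label{eq:H}
H(\tau):=\int e^{-\tau\lambda}\,d\mu=(\pi\tau)^{-1/2}\int_d^\infty e^{-t^2/(4\tau)}W(t)\,dt .
\end{equation}
For $\tau\le1/N$ this is at most $e^{-d^2N/4}$ in modulus, which suffices. So let $1/N\le\tau\le N$.

\emph{Step 1: Moments.} Put $\nu=3-2s$. In the sense of distributions, $V''=(-\p^2)^{1-s}W$. Since $W$ is even and vanishes on $[-d,d]$, there is $c_s>0$ with
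\[
V''(x)=-c_s\int_d^\infty W(t)\big((t-x)^{-\nu}+(t+x)^{-\nu}\big)\,dt=-2c_s\sum_{k\ge0}\binom{-\nu}{2k}m_kx^{2k}
\]
for $|x|<d$, where $m_k=\int_d^\infty W(t)t^{-\nu-2k}dt$. As $V(0)=V'(0)=0$, the function $V$ extends holomorphically, with $|V|\le C$ on the disc $|x|\le d/2$. The two constants theorem gives $|V|\le C\eps^{\alpha_0}$ on $|x|\le d/4$, with an absolute $\alpha_0>0$. Since $\binom{-\nu}{2k}\ge1$, Cauchy's estimates yield $d^{2k}|m_k|\le C\eps^{\alpha_0}64^k$.

Substitute $d/t=\sin\vartheta$. Then $\cos2k\vartheta=T_k(1-2d^2/t^2)$, where $T_k$ is the Chebyshev polynomial. As a polynomial in $d^2/t^2$, its coefficients have absolute sum $T_k(3)\le6^k$. Hence
\begin{equation}\label{eq:cheb}
\Big|\int_d^\infty W(t)\,t^{-\nu}\cos(2k\vartheta)\,dt\Big|\le C\min\{1,\eps^{\alpha_0}384^k\}.
\end{equation}

\emph{Step 2: Approximation of the Gaussian.} With $b=d^2/(4\tau)$, we have $e^{-t^2/(4\tau)}=(d/t)^\nu G(\vartheta)$, where $G(\vartheta)=(\sin\vartheta)^{-\nu}e^{-b/\sin^2\vartheta}$. On $(0,\pi)$ we expand
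\[
G=G_0+2\sum_{k\ge1}G_k\cos2k\vartheta,\qquad G_k=\frac1\pi\int_0^\pi G(\vartheta)e^{2ik\vartheta}\,d\vartheta .
\]
Let $x=\min\{\Re\vartheta,\pi-\Re\vartheta\}$. In the triangle $0\le\Im\vartheta\le x/2$ we have $|\tan\arg\sin\vartheta|\le\frac12$ and $cx\le|\sin\vartheta|\le Cx$, so that $\Re(\sin^{-2}\vartheta)\ge cx^{-2}$. Moving the contour to the upper sides of the triangle, we obtain
\[
|G_k|\le C\int_0^{\pi/2}x^{-\nu}e^{-cb/x^2-kx}\,dx\le Cb^{-\nu/2}\exp\big(-c(bk^2)^{1/3}\big).
\]
Insert the expansion into \eqref{eq:H}. Fix $c_1>0$ with $384^{c_1N}\le\eps^{-\alpha_0/2}$, and use the second bound in \eqref{eq:cheb} for $k\le c_1N$ and the first one otherwise. With $X=(N^2/\tau)^{1/3}\in[N^{1/3},N]$, we get
\[
|H(\tau)|\le CN^2\Big(\eps^{\alpha_0/2}+\sum_{k>c_1N}e^{-cX(k/N)^{2/3}}\Big)\le Ce^{-cX}.\qedhere
\]
\end{proof}

Let $f$ be supported in $\overline O$ and $\varphi$ in $O''\Subset O$. Let $\mu$ be the difference of the spectral measures of $P_1$ and $P_2$ for the pair $(f,\varphi)$, so that $\int m\,d\mu=(m(P_1)f,\varphi)-(m(P_2)f,\varphi)$. Fix $d>0$ smaller than the distance from $O''$ to the complement of $O$. Then $W=0$ on $[-d,d]$. For $|x|\le d$, the function $\varphi_x=\varphi-\cos(x\sqrt P)\varphi$ is independent of $j$, is supported in $O$ and has mean zero. Moreover,
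\begin{equation}\label{eq:V}
V(x)=(f,D_s\varphi_x),\qquad\text{and}\qquad V(x)=(D_sf,\varphi_x)\quad\text{if $f$ has mean zero}.
\end{equation}
Taking $f,\varphi\in L^2(O'')$ and using the first identity, Lemma \ref{lem:moment} gives the following.

\begin{prop}\label{prop:short}
Let $\omega\Subset O$ and $\|D_s\|_{L^2_\diamond(O)\to L^2(O)}\le\eps$. Then, for $N^{-1}\le T\le N$,
\begin{equation}\label{eq:short}
\sup_{0<t\le T}\|J_1^*e^{-tP_1}J_1-J_2^*e^{-tP_2}J_2\|\le C\exp\big(-c(N^2/T)^{1/3}\big).
\end{equation}
\end{prop}

\subsection{An approximate intertwining operator}
From now on, $S_j=e^{-\tau P_j}$, and $K,\delta$ are as in Lemma \ref{lem:control}.

\begin{prop}\label{prop:U}
Assume that $P_1$ satisfies \eqref{eq:SI} on $\omega$, that $\tau\le\min\{\tau_0,1\}$, and that
\begin{equation}\label{eq:Hyp}
\|J_1^*S_1^kJ_1-J_2^*S_2^kJ_2\|\le\delta^2K^{-2}\qquad\text{for }k=1,2,3,4 .
\end{equation}
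Then there is $U:L^2(M_1)\to L^2(M_2)$ with $\|U\|\le2$ and
\begin{equation}\label{eq:U}
\|US_1-S_2U\|\le4\delta,\qquad\|UJ_1-S_2J_2\|\le4\delta,\qquad\|J_2^*U-J_1^*S_1\|\le4\delta .
\end{equation}
Moreover, for every $m\in H^2((0,1))$,
\begin{equation}\label{eq:Um}
\|Um(S_1)-m(S_2)U\|\le C\delta\|m\|_{H^2((0,1))}.
\end{equation}
The same estimates hold for $U^*$ with the indices exchanged.
\end{prop}

\begin{proof}
Expanding the squares and using \eqref{eq:Hyp}, we find for $f,f'\in L^2(\omega)$ that
\begin{equation}\label{eq:gram}
\|S_2J_2f+S_2^2J_2f'\|\le\|S_1J_1f+S_1^2J_1f'\|+\delta K^{-1}(\|f\|+\|f'\|).
\end{equation}
Write $S_1=S_1J_1Q+R$ as in Lemma \ref{lem:control}, and define $U=S_2J_2Q$. Let $\|u\|=1$. Taking $f=Qu$ and $f'=0$ in \eqref{eq:gram} gives $\|Uu\|\le1+2\delta\le2$. Taking $f=QS_1u$ and $f'=-Qu$ gives
\[
\|(US_1-S_2U)u\|\le\|(S_1R-RS_1)u\|+2\delta\le4\delta .
\]
For $w\in L^2(\omega)$ with $\|w\|=1$, taking $f=QJ_1w-w$ and $f'=0$ gives
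\[
\|(UJ_1-S_2J_2)w\|\le\|RJ_1w\|+2\delta\le3\delta .
\]
Finally, $J_2^*U-J_1^*S_1=(J_2^*S_2J_2-J_1^*S_1J_1)Q-J_1^*R$ has norm at most $2\delta$.

By Duhamel's formula, $\|Ue^{i\xi S_1}-e^{i\xi S_2}U\|\le4\delta|\xi|$. We extend $m$ to $H^2(\R)$ and use Fourier inversion together with $\int|\xi||\widehat m|\,d\xi\le C\|m\|_{H^2}$. This proves \eqref{eq:Um}. The last claim follows by taking adjoints.
\end{proof}

The hypothesis \eqref{eq:Hyp} follows from \eqref{eq:short}. Indeed, let $\tau=L/N$ and $T=4\tau$. Then the right hand side of \eqref{eq:short} is $C\exp(-cL^{2/3}/\tau)$. If $L\ge1$ is a sufficiently large constant and $N$ is large, this is at most $\delta^2K^{-2}=e^{-(2C_1+2)/\tau}$. We fix such an $L$, so that
\begin{equation}\label{eq:tau}
\tau=L/N,\qquad\delta=\eps^{1/L}.
\end{equation}

\subsection{Quantitative unique continuation}\label{sec:ucp}
Here we prove Theorem \ref{thm:ucp}. Decreasing $\rho$, we may assume $\rho\le1/(8\Lambda)$. By Hessian comparison, $r_q=d(\cdot,q)$ is then smooth with $|\nabla^2r_q|\le C$ on $\{\rho/2\le r_q\le4\rho\}$, for every $q\in M$.

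\begin{prop}\label{prop:step}
Let $0<\ell_0\le\ell\le\rho$. There are $\kappa\in(0,\frac12]$ and $N_*$, depending only on $n,\Lambda,\rho,\ell_0$, such that the following holds for $N\ge N_*$ and $h=N^{-\kappa/16}$. If $\|u\|\le1$ and
\[
\sup_{|t|\le\ell}\|\cos(t\sqrt P)u\|_{L^2(B(q,\rho))}\le e^{-N},
\]
then $\|\exp(-\tfrac14N^{-3/4}P)u\|_{L^2(B(q,\rho+\ell-2h))}\le\exp(-N^{3/5})$.
\end{prop}

\begin{proof}
\emph{Step 1: Set-up.} Let $v(z)=e^{-P/(4z)}u$ for $\Re z>0$. Then $\|v\|\le1$ and $4z^2v'=Pv$. By \eqref{eq:gauss} and the hypothesis,
\begin{equation}\label{eq:obs}
\|v(z)\|_{L^2(B(q,\rho))}\le CN^{1/2}e^{-\ell^2\Re z}\qquad\text{for }\Re z\ge1,\ |z|\le2N .
\end{equation}
Let $\chi\in[0,1]$ be a smooth radial cut-off which vanishes for $r_q\le\rho-h$ and equals one for $r_q\ge\rho-h/2$, with $|\nabla\chi|^2+|\Delta\chi|\le Ch^{-2}$. Set
\[
\phi=(\rho+\ell-h-r_q)_+^2,\qquad F(z)=\chi e^{z\phi}v(z).
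\]
On $\supp\chi$, the weight $\phi$ is $C^{1,1}$ and satisfies $0\le\phi\le\ell^2$, $|\nabla^2\phi|\le C$ and $|\nabla\phi|^2=4\phi$. Thus $F$ is holomorphic with values in $H^2(M)$. By the identity $|\nabla\phi|^2=4\phi$, the terms $z\phi F$ and $-\frac z4|\nabla\phi|^2F$ cancel in the equation for $F$, which reads
\begin{equation}\label{eq:F}
zF'=\frac1{4z}PF+\mathcal AF+\mathcal E,\qquad \mathcal A=\frac12\nabla\phi\cdot\nabla+\frac14\Delta\phi,\qquad\mathcal E=\frac{e^{z\phi}}{4z}\big(2\nabla\chi\cdot\nabla v+v\Delta\chi\big).
\end{equation}
The operator $\mathcal A$ is skew-symmetric. We work in
\[
\mathcal D=\{z:\ \Re z>\sqrt N,\ |z|<N\}.
\]
Cauchy's estimates on unit discs and \eqref{eq:obs} bound $v'$, $v''$, and hence $Pv$, $Pv'$, on $B(q,\rho)$. Caccioppoli's inequality then bounds $\nabla v$ and $\nabla v'$ on $\supp\nabla\chi$. All these bounds have the form $N^Ce^{-\ell^2\Re z}$. Since $\phi\le\ell^2$ on $\supp\chi$,
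\begin{equation}\label{eq:E}
\|\mathcal E\|+\|z\mathcal E'\|\le N^C\quad\text{in }\mathcal D .
\end{equation}

Let $\psi=\log\|F\|$ and $\Psi=(|z|/N)^\kappa\Re z$. We claim that, for a suitable $\kappa$,
\begin{equation}\label{eq:claim}
\psi\le\Psi+\sqrt N\quad\text{in }\mathcal D .
\end{equation}
This holds on $\p\mathcal D$, because $\psi\le\Re z$. Suppose that it fails in $\mathcal D$. Then $\psi-\Psi$ has an interior maximum at a point $z_*$ with $\|F(z_*)\|\ge e^{\sqrt N}$, and $\psi$ is smooth near $z_*$.

\emph{Step 2: A differential inequality at $z_*$.} Write $z=e^{\sigma+i\vartheta}$, so that $\p_\sigma F=zF'$. Put $b=\Re\frac1{4z}>0$, and note that $\p_\sigma b=-b$. We define
\[
\mathcal N=\frac{b\|\nabla F\|^2}{\|F\|^2},\qquad X=\frac{bPF-\mathcal NF}{\|F\|},\qquad Y=\frac{(zF')^\perp}{\|F\|},\qquad e=\frac{\Re(\mathcal E,F)}{\|F\|^2},
\]
where $\perp$ denotes the component orthogonal to $F$. Note that $X\perp F$. Differentiating, and using \eqref{eq:F} for the first identity and holomorphy for the last, we obtain
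\begin{equation}\label{eq:ids}
\psi_\sigma=\mathcal N+e,\qquad\mathcal N_\sigma+\mathcal N=2\Re(Y,X),\qquad\psi_{\sigma\sigma}+\psi_{\vartheta\vartheta}=2\|Y\|^2 .
\end{equation}
At $z_*$ we have $\|zF'\|^2/\|F\|^2=\psi_\sigma^2+\psi_\vartheta^2+\|Y\|^2\le CN^2$, by comparison with the derivatives of $\Psi$. Together with \eqref{eq:E}, this shows that $|e|$, $|e_\sigma|$ and $\|\mathcal E\|/\|F\|$ are at most one at $z_*$, if $N$ is large.

Next we pair \eqref{eq:F} with $X/\|F\|$ and take real parts. The left hand side gives $\Re(Y,X)$. Since $bPF=\|F\|X+\mathcal NF$, the term $\frac1{4z}PF$ gives $\|X\|^2$. For the term $\mathcal AF$, skew-symmetry yields $\|F\|\Re(\mathcal AF,X)=b\Re(\mathcal AF,PF)$. We estimate this by Rellich's identity
\[
\Re(\nabla\phi\cdot\nabla F,PF)=\int_M\nabla^2\phi(\nabla F,\nabla\overline F)-\frac12\Delta\phi\,|\nabla F|^2
\]
and by $b|(F\Delta\phi,PF)|\le C(\|X\|+\mathcal N)\|F\|^2$. Altogether,
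\[
\|X\|^2\le\|Y\|\|X\|+C\mathcal N+C\|X\|,\qquad\text{whence}\qquad\|X\|^2\le2\|Y\|^2+C_2(\mathcal N+1).
\]
Here $C_2\ge1$ depends only on $n,\Lambda,\rho$. By \eqref{eq:ids},
\[
\mathcal N_\sigma+\mathcal N\le2C_2\|Y\|^2+\frac{\|X\|^2}{2C_2}\le(2C_2+1)\|Y\|^2+\frac{\mathcal N+1}2 .
\]
Rewriting this in terms of $\psi$, we arrive at
\begin{equation}\label{eq:diffineq}
\tfrac12\psi_\sigma\le C_2\psi_{\sigma\sigma}+(C_2+1)\psi_{\vartheta\vartheta}+2\qquad\text{at }z_* .
\end{equation}

\emph{Step 3: Conclusion.} We have $\Psi=N^{-\kappa}e^{(1+\kappa)\sigma}\cos\vartheta$. Hence, at the maximum point,
\[
\psi_\sigma=(1+\kappa)\Psi,\qquad\psi_{\sigma\sigma}\le(1+\kappa)^2\Psi,\qquad\psi_{\vartheta\vartheta}\le-\Psi .
\]
Choose $\kappa\in(0,\frac12]$ with $C_2(1+\kappa)^2\le C_2+1$. Then \eqref{eq:diffineq} gives $\Psi(z_*)\le4$. But $\Psi\ge N^{1/4}$ in $\mathcal D$. This contradiction proves \eqref{eq:claim}.

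Finally, take $z=N^{3/4}$, so that $\Psi(z)=zh^4$ and $zh^2\ge N^{5/8}$. On $\{\rho\le r_q\le\rho+\ell-2h\}$ we have $\chi=1$ and $\phi\ge h^2$. By \eqref{eq:claim}, the norm of $v(z)$ on this set is at most $\exp(-zh^2+zh^4+\sqrt N)$. On $B(q,\rho)$ we use \eqref{eq:obs}. For large $N$, the sum of the two bounds is at most $\exp(-N^{3/5})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
We may assume that $T\le\Lambda$ and that $N$ is large. Let $k_0=\lceil\Lambda/\rho\rceil$ and $\ell=T/k_0\in[\rho/k_0,\rho]$. Starting from $(u_0,r_0,N_0)=(u,r,N)$, set
\[
h_k=N_k^{-\kappa/16},\quad u_{k+1}=\exp(-\tfrac14N_k^{-3/4}P)u_k,\quad r_{k+1}=r_k+\ell-3h_k\ge\rho,\quad N_{k+1}=\sqrt{N_k}.
\]
We claim that, for $0\le k\le k_0$,
\[
\sup_{|t|\le T-k\ell}\|\cos(t\sqrt P)u_k\|_{L^2(B(p,r_k))}\le e^{-N_k}.
\]
Assume this for some $k<k_0$, and let $|t_0|\le T-(k+1)\ell$. By the product formula for the cosine, $\cos(t_0\sqrt P)u_k$ satisfies the hypothesis of Proposition \ref{prop:step} at every $q$ with $d(q,p)\le r_k-\rho$. Let $q$ run through an $h_k$-net of these points, with at most $Ch_k^{-n}$ elements. The balls $B(q,\rho+\ell-2h_k)$ cover $B(p,r_{k+1})$, and $Ch_k^{-n}\exp(-N_k^{3/5})\le e^{-N_{k+1}}$. This proves the claim.

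For $k=k_0$ we obtain $\|e^{-\tau P}u\|_{L^2(B(p,r+T-h))}\le\exp(-N_{k_0})$ for some $\tau,h\le CN^{-c}$. Moreover, $\|u-e^{-\tau P}u\|\le C\sqrt\tau$. By Bishop's inequality, the shell $B(p,r+T)\setminus B(p,r+T-h)$ has volume at most $Ch$. The H\"older and Sobolev inequalities therefore bound the norm of $u$ on this shell by $Ch^c$. Since $N_{k_0}$ is a fixed positive power of $N$, the theorem follows.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let $E=1$ and $O'\Subset O''\Subset O$. Let $\varphi$ be supported in $O''$ with $\|\varphi\|_{H^1}\le1$. The measure $\mu$ of the pair $(f,\varphi)$ has total variation at most $C$ and is supported in $[\bar\lambda,\infty)$. By the second identity in \eqref{eq:V}, $|V|\le C\eps$ on $[-d,d]$. Lemma \ref{lem:moment} with $T=\sqrt N$ gives
\[
|(D_1f,\varphi)|=\Big|\int_0^\infty\!\!\int e^{-t\lambda}\,d\mu\,dt\Big|\le C\sqrt Ne^{-c\sqrt N}+Ce^{-\bar\lambda\sqrt N}.
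\]
The theorem follows from Lemma \ref{lem:smooth} and the duality between $H^1(O')$ and $\widetilde H^{-1}(O')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Let $\|D_s\|_{L^2_\diamond(O)\to L^2(O)}\le\eps$ and $O'\Subset\omega\Subset O$. Let $\tau,\delta$ be as in \eqref{eq:tau}, and let $U$ be given by Proposition \ref{prop:U}. By \eqref{eq:U} and \eqref{eq:Um}, consecutive operators in the list
\[
J_2^*m(S_2)S_2J_2,\qquad J_2^*m(S_2)UJ_1,\qquad J_2^*Um(S_1)J_1,\qquad J_1^*S_1m(S_1)J_1
\]
differ by at most $C\delta\|m\|_{H^2}$. For $t\ge4\tau$ we choose $m(x)=x^{t/\tau-1}$ and obtain
\[
\|J_1^*e^{-tP_1}J_1-J_2^*e^{-tP_2}J_2\|\le C(t/\tau)^2\delta .
\]
For $t\le4\tau$, the left hand side is at most $\delta$, by \eqref{eq:short} and the choice of $L$. If $f$ has mean zero, then $P_j^{-1}f=\int_0^\infty e^{-tP_j}f\,dt$ and $\|e^{-tP_j}f\|\le e^{-\bar\lambda t}\|f\|$. Splitting the integral at $t=N$ gives
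\[
\|D_1\|_{L^2_\diamond(\omega)\to L^2(\omega)}\le CN^5\eps^{1/L}+C\eps^{\bar\lambda}\le C\eps^\alpha .
\]
Now let $f,\varphi\in C_c^\infty(O')$, where $f$ has mean zero. By Lemma \ref{lem:smooth} with $O''=\omega$,
\[
|(D_1f,\varphi)|=|(D_1\mathcal Sf,\mathcal S\varphi)|\le C\eps^\alpha\|f\|_{H^{-1}}\|\varphi\|_{H^{-1}} .
\]
We conclude by density and duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Choose $\rho=\min\{r_0,\Lambda^{-1}\}/20$ and $p_0$ with $B(p_0,20\rho)\subset O$. Set $\omega=B(p_0,10\rho)$ and $O'=B(p_0,\rho)$. The distances $d_1$ and $d_2$ agree on $B(p_0,6\rho)$, since minimizing geodesics between its points stay in $O$.

Hypothesis \eqref{eq:Hyp} holds with $\tau,\delta$ as in \eqref{eq:tau}. In case (i) this follows from Proposition \ref{prop:short}, whose proof does not require $M_1=M_2$. In case (ii) it is immediate, with $L=2C_1+2$. Let $U$ be given by Proposition \ref{prop:U}. Each statement below also holds for $U^*$ with the indices exchanged.

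\emph{Step 1: $U$ respects distances to $O'$.} We show that there is $\beta_0\in(0,\frac14]$ with the following property. If $p\in O'$, $3\rho\le R\le\Lambda$, and $f\in H^1(M_1)$ vanishes in $B_1(p,R)$, then
\begin{equation}\label{eq:support}
\|Uf\|_{L^2(B_2(p,R-N^{-1/4}))}\le CN^{-\beta_0}\|f\|_{H^1}.
\end{equation}
Let $\|f\|_{H^1}=1$ and $u=S_2^2Uf$. For $|t|\le\Lambda$, the functions
\[
x^2\big(1-\tau^{-1}\log x\big)^{1/2}\qquad\text{and}\qquad x^2\cos\big(t(-\tau^{-1}\log x)^{1/2}\big)
\]
have norm at most $CN^2$ in $H^2((0,1))$. Using them in \eqref{eq:Um}, together with \eqref{eq:U}, gives $\|u\|_{H^1}\le C$ and
\[
\|J_2^*\cos(t\sqrt{P_2})u-J_1^*S_1^3\cos(t\sqrt{P_1})f\|\le CN^2\delta .
\]
For $|t|\le T:=R-\rho-N^{-1/4}$, the wave $\cos(t\sqrt{P_1})f$ vanishes in $B_1(p,\rho+N^{-1/4})$. By the Gaussian bound following \eqref{eq:gauss}, its image under $S_1^3$ has norm at most $Ce^{-\sqrt N/(12L)}$ on $B(p,\rho)$. Hence
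\[
\sup_{|t|\le T}\|\cos(t\sqrt{P_2})u\|_{L^2(B(p,\rho))}\le Ce^{-c\sqrt N}.
\]
Theorem \ref{thm:ucp} now gives \eqref{eq:support} with $u$ in place of $Uf$. This suffices, because $\|u-Uf\|\le2\|(S_1^2-1)f\|+C\delta\le CN^{-1/2}$.

\emph{Step 2: $U$ almost preserves constants.} By \eqref{eq:U}, $\|(1-S_1)U^*1\|\le C\delta$. Since $1-e^{-\tau\bar\lambda}\ge c/N$, the function $U^*1$ is within $CN\delta$ of a constant. Also $\|J_1^*U^*1-1\|_{L^2(\omega)}\le C\delta$. Therefore $\|U^*1-1\|\le CN\delta$.

\emph{Step 3: Matching points.} Let $h=N^{-\beta_0/(2n+3)}$. We show that for every $x\in M_1$ there is $y\in M_2$ with
\begin{equation}\label{eq:match}
|d_1(x,p)-d_2(y,p)|\le3h\qquad\text{for all }p\in O' .
\end{equation}
If $x\in B(p_0,5\rho)$, take $y=x$. Otherwise $d_1(x,p)\ge4\rho$ for all $p\in O'$. Put $f=(h-d_1(\cdot,x))_+$. Then $\|f\|_{H^1}\le C$, and Step 2 gives $|(Uf,1)|\ge ch^{n+1}$.

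Take a partition of unity on $M_2$ with at most $Ch^{-n}$ elements $\varphi_i$, supported in balls $B_2(y_i,h)$ and satisfying $\|\varphi_i\|_{H^1}\le Ch^{-1}$. For some $i$ we have $|(Uf,\varphi_i)|\ge ch^{2n+1}$. We claim that $y=y_i$ satisfies \eqref{eq:match}.

If $d_2(y,p)<d_1(x,p)-3h$, apply \eqref{eq:support} to $f$ with $R=d_1(x,p)-h$. If $d_2(y,p)>d_1(x,p)+3h$, apply its analogue for $U^*$ to $\varphi_i$ with $R=d_2(y,p)-h$. In both cases
\[
|(Uf,\varphi_i)|\le CN^{-\beta_0}h^{-1}=Ch^{2n+2},
\]
which is impossible for large $N$. This proves \eqref{eq:match}. By symmetry, every $y\in M_2$ is matched with some $x\in M_1$.

\emph{Step 4: Conclusion.} Let $Y\ni p_0$ be a finite $h$-net of $O'$, and let $\mathcal R$ consist of the vectors $d_1(x,\cdot)|_Y$, with $x$ in a finite $h$-net of $M_1$. By Step 3, $\mathcal R$ satisfies the hypothesis of Theorem \ref{thm:FILLN} for both manifolds, with $5h$ in place of $h$ and $2/\rho$ in place of $\Lambda$. Composing one of the resulting diffeomorphisms with the inverse of the other gives \eqref{eq:bilip} with $\eta=Ch^{1/12}$.
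\end{proof}

\section{Proof of the main results for the spectral fractional Laplacian}\label{sec:spectral}

Since $\p\Omega$ is only Lipschitz, we avoid unique continuation up to the boundary. Instead, we enlarge the measurement set so that it contains a boundary collar.

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
Lemma \ref{lem:smooth}, Proposition \ref{prop:short} and the proof of Theorem \ref{thm:single} apply without change. Choose an open set $A_+$ with $A\Subset A_+\Subset\Omega$ and $O\subset\omega:=\Omega\setminus\overline{A_+}$. For the H\"older estimate it suffices to verify \eqref{eq:SI}, and \eqref{eq:short} with $T\le1$, for this $\omega$. Proposition \ref{prop:U} and the proof of Theorem \ref{thm:holder} then carry over, with $O''\Subset O$ in Lemma \ref{lem:smooth}.

\emph{Step 1: The spectral inequality.} Let $u\in\operatorname{Ran}1_{[0,\kappa^2]}(P)$. The function $v(x,y)=P^{-1/2}\sinh(y\sqrt P)u(x)$ solves a uniformly elliptic equation with Lipschitz coefficients in $\Omega\times(-1,1)$. Its $H^1$ norm is at most $Ce^{2\kappa}\|u\|$, and its Cauchy data on $\{y=0\}$ are $(0,u)$. For such equations, the Cauchy data on an open piece of a hypersurface control the solution on compact subsets with a H\"older modulus \cite[Theorems 1.7 and 5.1]{ARRV09}. Together with interior estimates for $\p_yv$, this gives
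\[
\|u\|_{L^2(\overline{A_+})}\le C\|u\|_{L^2(\omega)}^{\alpha_1}\big(e^{2\kappa}\|u\|\big)^{1-\alpha_1}
\]
for a uniform $\alpha_1\in(0,1)$. Adding $\|u\|_{L^2(\omega)}$ to both sides and rearranging gives \eqref{eq:SI}.

\emph{Step 2: Short times.} Let $f\in L^2(\omega)$ with $\|f\|=1$, and let $w(t)=(e^{-tP_1}-e^{-tP_2})f$, extended by zero to $t<0$. Then $\|w(t)\|\le2$, and $w$ solves the standard heat equation in $\R\times(\Omega\setminus\overline A)$. So $w(t,\cdot)$ is real-analytic in the connected set $\Omega\setminus\overline A$, with bounds on compact subsets that are uniform in $t$. By propagation of smallness for analytic functions \cite{V99}, each compact $\Sigma\subset\Omega\setminus\overline A$ has an exponent $\alpha_2>0$ such that
\[
\|w(t)\|_{C^1(\Sigma)}\le C\|w(t)\|_{L^2(O')}^{\alpha_2}.
\]
Let $\chi$ be smooth, equal to one on $\omega$ and zero near $\overline A$, and take $\Sigma=\supp\nabla\chi$. Then $\chi w$ solves the Dirichlet heat equation in $\Omega$ with zero initial data and source $-[\Delta,\chi]w$. For $T\le1$, Duhamel's formula yields
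\[
\sup_{t\le T}\|w(t)\|_{L^2(\omega)}\le C\sup_{t\le T}\|w(t)\|_{L^2(O')}^{\alpha_2}.
\]
We first apply this to $f\in L^2(O')$, where Proposition \ref{prop:short} bounds the right hand side. By self-adjointness, the result bounds the right hand side for all $f\in L^2(\omega)$. A second application gives \eqref{eq:short} on $\omega$, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
Let $O'\Subset O$ be a ball. Under the stated assumptions, \cite[Theorem 4.2]{BR25}, which rests on \cite{A88}, gives
\[
\|\gamma_1-\gamma_2\|_{L^\infty(\Omega)}\le C\big|\log\|L^1_{1,O'}-L^2_{1,O'}\|_{\widetilde H^{-1}(O')\to H^1(O')}\big|^{-\beta}
\]
when the norm on the right is small. By Theorem \ref{thm:spectral}, this norm is at most $C\eps^\alpha$.
\end{proof}

\section{Remarks on optimality}\label{sec:opt}

In both examples we measure the fractional data in the strong norm $\|\cdot\|_*$ of operators $\widetilde H^{-1}_\diamond(O)\to H^1(O)$. We use the formula
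\begin{equation}\label{eq:bal}
P^{-s}f=\frac{\sin\pi s}\pi\int_0^\infty\lambda^{-s}(P+\lambda)^{-1}f\,d\lambda,
\end{equation}
valid for $f$ of mean zero.

\subsection{The transfer is not Lipschitz}

\begin{prop}\label{prop:nolip}
On $M=(\R/2\pi\Z)^3$, with $O=\{\frac12<x_1<2\pi-\frac12\}$ and $O'=\{1<x_1<2\}$, the estimate of Theorem \ref{thm:holder} fails for $\alpha=1$. It fails even for metrics close to the flat one, and even with $\|\cdot\|_*$ on the right.
\end{prop}

\begin{proof}
Let $q\in C_c^\infty((-\frac14,\frac14))$ be real and even with $\int q=0$. Put
\[
g_t=dx_1^2+e^{tq(x_1)}dx_2^2+e^{-tq(x_1)}dx_3^2 .
\]
For small $t$, these metrics satisfy (A1), (A2) with fixed constants. Since $q$ is supported away from $\overline O$, the resolvent identity and \eqref{eq:bal} show that $L^{g_t}_{r,O}-L^{g_0}_{r,O}$, $r\in\{s,1\}$, has a derivative $\dot L_r$ at $t=0$ in the norm $\|\cdot\|_*$. A Lipschitz estimate would imply $\|\dot L_1\|_{\widetilde H^{-1}_\diamond(O')\to H^1(O')}\le C\|\dot L_s\|_*$, with $C$ independent of $q$.

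Consider the Fourier mode $l=(l_2,l_3)\ne0$ in $(x_2,x_3)$; the mode $l=0$ does not depend on $t$. Let $\xi=(|l|^2+\lambda)^{1/2}\ge1$. The Green function of $-\p_1^2+\xi^2$ is $\cosh(\xi(x-y-\pi))/(2\xi\sinh\pi\xi)$ for $0<x-y<2\pi$. It follows that the derivative of the resolvent has, for $x,y\in(\frac12,2\pi-\frac12)$, the kernel
\[
(l_2^2-l_3^2)\,\frac{\cosh(\xi(x+y-2\pi))}{8\xi^2\sinh^2\pi\xi}\,e^{3\xi/4}\,b_q(\xi),\qquad b_q(\xi):=e^{-3\xi/4}\int q(y)\cosh(2\xi y)\,dy .
\]
Using $|x+y-2\pi|\le2\pi-1$ for the first bound, and $l=(1,0)$, $\lambda=0$ for the second, we get
\[
\|\dot L_s\|_*\le C\sup_{l\neq0}\int_0^\infty\lambda^{-s}|b_q(\xi)|e^{-\xi/8}\,d\lambda,\qquad\|\dot L_1\|_{\widetilde H^{-1}_\diamond(O')\to H^1(O')}\ge c|b_q(1)| .
\]

The functions $b_q$ are dense in $C_0([1,\infty))$. Indeed, let a finite measure $\mu$ annihilate all of them. Then $\int\cosh(2\xi y)e^{-3\xi/4}d\mu(\xi)$ is constant for $|y|<\frac14$. By analyticity it is constant on the imaginary axis, which forces $\mu=0$.

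We may thus approximate a continuous function with values in $[0,1]$ which equals one at $\xi=1$ and vanishes for $\xi\ge1+\kappa$. For small $\kappa>0$, this gives $q$ with $|b_q(1)|\ge\frac12$ and $\|\dot L_s\|_*\le C\kappa^{1-s}$. Letting $\kappa\to0$ yields a contradiction.
\end{proof}

\subsection{The logarithm is necessary}

\begin{prop}\label{prop:nolog}
Let $M=(\R/\Z)\times(\R/2\pi\Z)^{n-1}$ and $O=\{0<x_1<\frac1{10}\}$. For all large $k\in\mathbb N$ there are metrics $g^\pm$ in a fixed class $\mathcal M(n,\Lambda)$, both Euclidean on $O$, such that
\[
\|L^+_{s,O}-L^-_{s,O}\|_*\le Ce^{-ck},
\]
while $e^{-\eta}g^+\le\Phi^*g^-\le e^\eta g^+$ implies $\eta\ge ck^{-3}$ for every diffeomorphism $\Phi$. In particular, no modulus that is $o(|\log\eps|^{-3})$ is possible in Theorem \ref{thm:log}(i).
\end{prop}

\begin{proof}
Take $0\le\chi_1\in C_c^\infty((0.2,0.3))$ with $\int\chi_1=1$, and let $\chi_2=\chi_1(\cdot-0.4)$. Set
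\[
g^\pm=\big(1+k^{-3}(\chi_1(x_1)\pm\chi_2(x_1))\cos kx_2\big)^2\,dx^2 .
\]
These metrics converge to the flat one in $C^2$, so they lie in a fixed class $\mathcal M(n,\Lambda)$.

\emph{Step 1: The metrics are far apart.} The $x_1$-circle at $x_2=\pi/k$ has $g^+$-length $1-2k^{-3}$. Consider now a non-contractible loop of $g^-$-length at most one. Its Euclidean length is at most $1+Ck^{-3}$. Hence it winds once around the first factor, and $x_2$ varies by $O(k^{-3/2})$ along it. So $\cos kx_2$ is constant along the loop up to $O(k^{-1/2})$. As $\int(\chi_1-\chi_2)=0$, the $g^-$-length of the loop is at least $1-Ck^{-7/2}$. Diffeomorphisms preserve non-contractibility, and therefore $\eta\ge ck^{-3}$.

\emph{Step 2: The data are close.} Let $\Theta$ be the Fourier multiplier in $x_2$ which equals $(-1)^j$ on the frequencies in $jk+[-k/2,k/2)$, $j\in\Z$. It commutes with derivatives and anticommutes with multiplication by $e^{\pm ikx_2}$. Hence $P^-\Theta=\Theta P^+$ for $x_1\notin\supp\chi_1$, while $P^-=P^+$ for $x_1\notin\supp\chi_2$.

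Choose $\zeta=\zeta(x_1)\in C_c^\infty((0.4,0.9))$ with $\zeta=1$ on $[0.5,0.8]$, and put $Z=1+\zeta(\Theta-1)$. For $f\in\widetilde H^{-1}_\diamond(O)$ and $u=(P^++\lambda)^{-1}f$, we have $Zf=f$ and
\[
(P^-+\lambda)Zu=f+w,\qquad w=-[\p_1^2,\zeta](\Theta-1)u .
\]
Only modes $l\in\Z^{n-1}$ with $|l_2|\ge k/2$ occur in $w$. In a fixed neighbourhood of $\supp\zeta'$, the Fourier coefficients of $u$ solve $u_l''=(|l|^2+\lambda)u_l$. So their $H^1$ norms on $\supp\zeta'$ are at most $Ce^{-c|l|}\|u_l\|$. It follows that
\[
\|w\|\le Ce^{-ck}\|u\|\le Ce^{-ck}(1+\lambda)^{-1/2}\|f\|_{H^{-1}} .
\]
Moreover, $w$ has mean zero, and $Zu=u$ on $O$. Therefore
\[
\|(P^++\lambda)^{-1}f-(P^-+\lambda)^{-1}f\|_{H^1(O)}\le\|(P^-+\lambda)^{-1}w\|_{H^1}\le\frac{Ce^{-ck}}{1+\lambda}\|f\|_{H^{-1}} .
\]
Inserting this into \eqref{eq:bal} completes the proof.
\end{proof}

\end{document}
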